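\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fT}{\mathfrak{T}}
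\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sacks}{\mathbb{S}^{\aleph_0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\covM}{\operatorname{cov}(\mathcal{M})}
\newcommand{\baire}{{}^{\omega}\omega}
\newcommand{\set}[2]{\{#1 \mid #2\}}
\newcommand{\seq}[2]{\langle #1 \mid #2\rangle}
\newcommand{\restr}{\mathord{\upharpoonright}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\new}{new}
\DeclareMathOperator{\ran}{ran}

\title{There may be no weakly tight mad families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is consistent, relative to $\ZFC$, that there is no weakly tight mad family. This confirms a conjecture of Raghavan and Stepr\=ans. The model is a ccc extension in which $\fb=\aleph_1$ and $\fs=\fa=\fc=\aleph_2$.

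In this model every forcing which adds an unbounded real destroys every mad family. In particular, there are no Miller-indestructible and no Cohen-indestructible mad families. Nevertheless, the model contains a universally Sacks-indestructible mad family.
\end{abstract}

\maketitle

\section{Introduction}

A maximal almost disjoint (mad) family may lose its maximality in a forcing extension, because a new infinite set can have finite intersection with all of its members. If a forcing $\PP$ adds no such set, the family is called $\PP$-indestructible. Indestructible families are the usual means of keeping $\fa$ small in a forcing construction, and under $\CH$ they are available for many forcings. A central problem of the subject is how much indestructibility can be obtained in $\ZFC$ alone. We begin with an account of earlier work.

A dominating real destroys all mad families of the ground model. On the other hand, Kunen \cite{Kunen} used $\CH$ to build a mad family which survives Cohen forcing. Indestructibility by the classical forcings was characterized by Hru\v{s}\'ak \cite{Hrusak}, Kurili\'c \cite{Kurilic}, and Brendle and Yatabe \cite{BY}. These notions form a hierarchy, in which Cohen-indestructibility implies Miller-indestructibility, and this in turn implies Sacks-indestructibility. Cohen-indestructible families exist if $\fb=\fc$ \cite{Hrusak} and, by a recent theorem of Pelayo G\'omez \cite{Pelayo}, if $\fd=\aleph_1$. Miller-indestructible families also exist if $\fa<\fs$ \cite{Guzman}. At the lower end of the hierarchy, Fischer and Schembecker \cite{FS} obtained from $\CH$ a mad family which is universally Sacks-indestructible, that is, preserved by all countable support products and iterations of Sacks forcing. Stepr\=ans asked whether Cohen-indestructible mad families exist in $\ZFC$, and Hru\v{s}\'ak asked the same for Sacks forcing; see \cite{BGHR} and also \cite{FM}.

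We are concerned with the following property, which is due to Hru\v{s}\'ak and Garc\'ia Ferreira \cite{HG}. Here $\cI(\A)$ is the ideal generated by $\A$ and the finite sets.

\begin{definition*}
A mad family $\A$ is weakly tight iff for every sequence $\seq{X_n}{n<\omega}$ of subsets of $\omega$ which are not in $\cI(\A)$ there is $A\in\A$ such that $A\cap X_n$ is infinite for infinitely many $n$.
\end{definition*}

If we ask for all $n$ instead of infinitely many, we get tightness, and tight families exist iff Cohen-indestructible ones do. Weak tightness is much easier to achieve. Raghavan and Stepr\=ans \cite{RS} constructed weakly tight families from $\fs\leq\fb$ and a pcf hypothesis, which was later removed in joint work with Mildenberger \cite{MRS}. They conjectured in \cite{RS} that there is no corresponding theorem in the remaining case $\fb<\fs$. Our main result, Theorem~\ref{THM_Main}, confirms this.

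\begin{theorem*}
If $\ZFC$ is consistent, then so is $\ZFC$ together with $\fb=\aleph_1$, $\fs=\fa=\covM=\fc=\aleph_2$ and ``there is no weakly tight mad family''.
\end{theorem*}

Since $\fb<\fs$ is necessary, the value of the continuum is the least possible. The theorem settles the existence problem for all forcings which add an unbounded real at once (see Corollary~\ref{COR_Main}).

\begin{corollary*}
It is consistent that every forcing which adds an unbounded real destroys every mad family, while there is a universally Sacks-indestructible mad family. In particular, $\ZFC$ proves the existence of neither Miller-indestructible nor Cohen-indestructible mad families.
\end{corollary*}

The model is obtained by a finite support iteration. At a stage where a mad family $\A$ is guessed, we would like to add sets $X_n$ such that any set with infinite intersection with infinitely many of them also has infinite intersection with an old member of $\A$. This has to remain true through all later stages, although these must add unsplit reals. We express it by the unboundedness of a sequence of countable Ramsey structures, which we call schemes. The sets $X_n$ can be added if $\A$ satisfies a certain richness condition. If this condition fails, then the counterexamples themselves form an unbounded sequence of schemes, and preserving this sequence prevents the guessed family from being maximal in the end.

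Several ingredients have well-known predecessors. Shelah \cite{Shelah} showed how to add unsplit reals and destroy mad families while keeping $\fb$ small, and Brendle \cite{Brendle} did so with ccc forcing. Our ultrafilters are related to those of Canjar \cite{Canjar} and of Guzm\'an and Kalajdzievski \cite{GK}, and their layered partition properties resemble those studied in \cite{Laflamme} and \cite{DT}. The plan of sealing a guessed object and then preserving the seal is familiar, for example from \cite{HR}. What is needed in addition is a partition property which is closed under composition (Lemma~\ref{LEM_Composition}) and the dichotomy just described (Proposition~\ref{PROP_Step}).

Section~\ref{SEC_Prelim} contains the Ramsey theory of schemes. In Section~\ref{SEC_Main} we construct the ultrafilters and the forcing, and prove the main theorem. Section~\ref{SEC_App} derives the consequences for indestructibility.

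\section{Preliminaries}\label{SEC_Prelim}

Mad families are infinite by convention. An \emph{interval} is a nonempty finite interval of $\omega$. A \emph{chain} is a set of pairwise disjoint intervals, ordered from left to right, and a \emph{partition} is a chain with union $\omega$. A chain $w$ lies \emph{inside} $X$ iff $\bigcup w\subseteq X$, and \emph{above} $m$ iff it lies inside $\omega\setminus m$. We write $I_*$ for the partition into singletons and identify subsets of $I_*$ with subsets of $\omega$. For a chain $I$ and $E\subseteq\omega$, the trace and the saturation of $E$ are
\[
\tr_I(E):=\set{J\in I}{J\cap E\neq\emptyset},\qquad \sat_I(E):=\bigcup\tr_I(E).
\]
A \emph{transversal} of a partition $I$ is a set which meets each $J\in I$ in at most one point. If $\Sigma,\Sigma'$ are sets of finite chains, then $\Sigma'$ is \emph{stronger} than $\Sigma$ iff every member of $\Sigma'$ contains a member of $\Sigma$ as a subset. The set of all one-element chains is denoted by $\one$, and $\one_I$ is the set of one-element subsets of $I$.

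A \emph{model} is a countable elementary submodel of $H(\omega_1)$.

\subsection{A partition relation}

\begin{definition}
A \emph{hypergraph on} an interval $J$ is a collection $\cG$ of subsets of $\mathcal{P}(J)\setminus\{\emptyset\}$, called edges. Thus, the vertices are the nonempty subsets of $J$. For a real number $r\geq1$, we call $\cG$ \emph{$r$-Ramsey} iff every function on the vertices with at most $r$ values is constant on some edge. For a set $P$ of vertices let $\cG\restr P:=\set{G\in\cG}{G\subseteq P}$.
\end{definition}

Empty edges are allowed. Taking products of functions shows:
\begin{equation}\label{EQ_Product}
\parbox{0.85\textwidth}{If $\cG\restr P$ is $rr'$-Ramsey and $P$ is split into at most $r$ classes, then $\cG\restr P'$ is $r'$-Ramsey for one of the classes $P'$.}
\end{equation}

\begin{definition}
Let $1\leq d<\omega$.
\begin{enumerate}
\item A \emph{$d$-colouring} is a function $c$ with at most $d$ values, defined on the pairs $(s,a)$ with $s\in[\omega]^{<\omega}$ and $a\in s\cup\{-1\}$. Values which we do not specify are irrelevant.
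\item Let $v$ be a chain and $\mathcal{X}\subseteq[\bigcup v]^{<\omega}$. We call $c$ \emph{predictable} on $\mathcal{X}$ (with respect to $v$) iff for all $s,s'\in\mathcal{X}$ we have $c(s,-1)=c(s',-1)$, and also $c(s,a)=c(s',a)$ whenever $J\in v$, $a\in s\cap J$ and $s,s'$ agree on $[0,\max J]$.
\item If $\Sigma$ is a set of finite chains and $G=\seq{G_J}{J\in v}$ with $G_J\subseteq\mathcal{P}(J)\setminus\{\emptyset\}$, let
\[
\Sigma\langle G\rangle:=\Big\{\bigcup_{J\in u}x_J \Bigm| u\in\Sigma,\ u\subseteq v,\ x_J\in G_J \text{ for all } J\in u\Big\}.
\]
\item Put $r_d(J):=2^{4^{\min J}/d}$. For a finite chain $w$ we write
\[
w\to(\Sigma')^{\Sigma}_d
\]
iff for every $d$-colouring $c$ and all $r_d(J)$-Ramsey hypergraphs $\cG_J$ on the intervals $J\in w$, there are $v\in\Sigma'$ with $v\subseteq w$ and edges $G_J\in\cG_J$ for $J\in v$ such that $c$ is predictable on $\Sigma\langle G\rangle$ with respect to $v$.
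\end{enumerate}
\end{definition}

\begin{remark}\label{REM_Pigeon}
The relation persists if we enlarge $w$, weaken $\Sigma'$, pass to a subset of $\Sigma$ or decrease $d$. If $w\to(\Sigma')^{\one}_d$ and $w$ is split into $d$ classes, then one class contains a member of $\Sigma'$. To see this, let $\{J\}$ be the only edge of $\cG_J$.
\end{remark}

A \emph{front} is a set $\Phi$ of nonempty finite chains such that every infinite chain has exactly one initial segment in $\Phi$. The next lemma is a variant of the theorem of Nash-Williams \cite{NW}.

\begin{lemma}\label{LEM_Front}
For all fronts $\Phi,\Phi'$ and every $d$ there is a front $\Phi''$, stronger than both, such that $w\to(\Phi')^{\Phi}_d$ for all $w\in\Phi''$.
\end{lemma}

\begin{proof}
It suffices to show that every infinite chain $Z$ has a finite initial segment $w$ with $w\to(\Phi')^\Phi_d$. Then we let $\Phi''$ consist of the shortest such initial segments which also contain members of $\Phi$ and $\Phi'$. After removing finitely many intervals we may assume that
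\[
d^{(m+1)2^m}\leq r_d(J)\quad\text{for all } J\in Z \text{ and } m=\min J.
\]
If there is no such $w$, K\"onig's lemma gives a $d$-colouring $c$ and $r_d(J)$-Ramsey hypergraphs $\cG_J$ for $J\in Z$ which are a counterexample for all initial segments simultaneously.

Let $T$ be the set of finite $s\subseteq\bigcup Z$ such that no proper initial segment of $\tr_Z(s)$ is in $\Phi$. Call $s\in T$ terminal iff $\tr_Z(s)\in\Phi$. The successors of a nonterminal $s$ are the sets $s\cup x$, where $\emptyset\neq x\subseteq J\in Z$ and $s\subseteq\min J$. As $\Phi$ is a front, $T$ is a well-founded tree. Well-order $T$ so that every node comes after its successors, and fix a nonprincipal ultrafilter on $Z$.

By recursion along this well-order we define functions $f_s$ on $s\cup\{-1\}$ and shrink sets $P_J$, which initially consist of all nonempty subsets of $J$. For terminal $s$ let $f_s:=c(s,\cdot)$. Let $s$ be nonterminal. For each $J\in Z$ with $s\subseteq\min J$, split $P_J$ according to the value of $f_{s\cup x}\restr(s\cup\{-1\})$. There are at most $d^{\min J+1}$ classes. Replace $P_J$ by a class given by \eqref{EQ_Product}, and let $f_{s,J}$ be the corresponding value. Let $f_s$ be the limit of the $f_{s,J}$ along the ultrafilter.

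Each $P_J$ is shrunk at most $2^{\min J}$ times. Hence, in the end $\cG_J\restr P_J$ is still $1$-Ramsey and has an edge $G_J$. Recursively choose an infinite $Z'\subseteq Z$ such that $f_{s,J}=f_s$ whenever $J\in Z'$ and $s\subseteq\min J\cap\bigcup Z'$ is a nonterminal node. Let $v\in\Phi'$ be an initial segment of $Z'$. If $s\in\Phi\langle G\restr v\rangle$ and $t$ is a predecessor of $s$ in $T$, then $c(s,\cdot)=f_s$ extends $f_t$. So $c$ is predictable on $\Phi\langle G\restr v\rangle$, a contradiction.
\end{proof}

\subsection{Schemes}

\begin{definition}
Let $I$ be a partition. A \emph{shape} on $I$ is a set of nonempty finite subsets of $I$ such that each $J\in I$ belongs to only finitely many of them. A \emph{scheme} on $I$ is a countable set $\fS$ of shapes on $I$ such that:
\begin{enumerate}[label=(S\arabic*)]
\item $\one_I\in\fS$.
\item For all $\Sigma,\Sigma'\in\fS$ and $m<\omega$ there is $\Sigma''\in\fS$, stronger than both, all of whose members lie above $m$.
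\item For all $\Sigma,\Sigma'\in\fS$ and all $d$ there is $\Sigma''\in\fS$ such that $w\to(\Sigma')^\Sigma_d$ for all $w\in\Sigma''$.
\end{enumerate}
A set $Z\subseteq I$ is \emph{$\fS$-positive} iff it contains a member of every $\Sigma\in\fS$.
\end{definition}

By (S2), positivity is invariant under finite changes. A countable increasing union of schemes on $I$ is a scheme, and being a scheme is absolute. The \emph{trivial scheme} on $I_*$ consists of the shapes $\set{\{a\}}{a\geq m}$ for $m<\omega$. Its positive sets are the infinite sets.

\begin{remark}\label{REM_Local}
Call a countable set $\fF$ of fronts \emph{closed} iff $\one\in\fF$ and for all $\Phi,\Phi'\in\fF$ and all $d$, some $\Phi''$ as in Lemma~\ref{LEM_Front} is in $\fF$. Every countable set of fronts extends to a closed one. Suppose that $\fF$ is closed and that a partition $I$ is split into finite sets, called blocks. Then the shapes
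\[
\set{w\in\Phi}{w\text{ lies above }m\text{ and is a subset of a block}}\qquad(\Phi\in\fF,\ m<\omega)
\]
form a scheme on $I$. We call it the \emph{localization} of $\fF$ to these blocks.
\end{remark}

Next, we substitute one scheme into the intervals of another.

\begin{definition}
Let $N$ be a model, $\fS\in N$ a scheme on $I$ and $\fL$ a scheme on a partition $K$. For $\Theta\in\fL$ and $F:\omega\to\fS$ let $\Theta[F]$ be the set of all chains $\bigcup_{J\in u}w_J$, where $u\in\Theta$ and each $w_J\in F(\min J)$ lies inside $J$. Put
\[
\fL[\fS]_N:=\fS\cup\set{\Theta[F]}{\Theta\in\fL,\ F\in N\cap{}^\omega\fS}.
\]
\end{definition}

\begin{lemma}\label{LEM_Composition}
$\fL[\fS]_N$ is a scheme on $I$.
\end{lemma}

\begin{proof}
Clearly, each $\Theta[F]$ is a shape on $I$ and (S1) holds. If we identify $\Sigma\in\fS$ with a constant function, then $\one_K[\Sigma]$ is stronger than $\Sigma$. So (S2) follows from (S2) for $\fL$ and, value by value, for $\fS$. Here and below, the required functions into $\fS$ can be found in $N$ by elementarity.

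For (S3) let $\Sigma,\Sigma'$ and $d$ be given. We may assume that $\Sigma'=\Theta'[F']$. Suppose that $\Sigma\in\fS$. Choose $h\in N$ such that every member of $\Sigma$ which is not above $m$ lies inside $h(m)$, and strengthen $F'$ so that all members of $F'(m)$ lie above $h(m)$. Then any member of $\Sigma$ which is contained in a member of $\Theta'[F']$ lies inside a single interval of $K$, and so belongs to $\one_K[\Sigma]$. Hence, we may also assume that $\Sigma=\Theta[F]$.

Let $e(m):=2d\cdot d^{2^m}\cdot2^{4^m}$. Choose $\Theta''\in\fL$ and $F_1,F''\in N\cap{}^\omega\fS$ such that for all $m$
\begin{align*}
w&\to(\Theta')^{\Theta}_d &&\text{for } w\in\Theta'',\\
w&\to(F'(m))^{F(m)}_{e(m)} &&\text{for } w\in F_1(m),\\
w&\to(F_1(m))^{F(m)}_{e(m)} &&\text{for } w\in F''(m).
\end{align*}
We show that $\Theta''[F'']$ is as required. Let $w=\bigcup_{J\in w'}w_J$ be one of its members, let $c$ be a $d$-colouring, and let $\cG_L$ be an $r_d(L)$-Ramsey hypergraph on $L$ for each $L\in w$.

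Let $\cG^*_L$ consist of all sets $P$ of vertices for which $\cG_L\restr P$ is $r_{2d}(L)$-Ramsey. Since $r_{2d}(L)^2=r_d(L)$, the hypergraph $\cG^*_L$ is $r_{2d}(L)$-Ramsey by \eqref{EQ_Product}. For $J\in w'$ let $\cH_J$ be the hypergraph on $J$ whose edges are the sets $F(\min J)\langle P\rangle$, where
\[
P=\seq{P_L}{L\in v},\qquad v\in F_1(\min J),\qquad v\subseteq w_J,\qquad P_L\in\cG^*_L.
\]
By the choice of $F''$, applied to the values of colourings at $-1$, the hypergraph $\cH_J$ is $r_1(J)$-Ramsey. So by the choice of $\Theta''$ there are $v'\in\Theta'$ with $v'\subseteq w'$ and edges $H_J\in\cH_J$ for $J\in v'$ such that $c$ is predictable on $\Theta\langle H\rangle$ with respect to $v'$. Say that $H_J$ is given by $\seq{P_L}{L\in v_J}$.

Fix $J\in v'$. For $t\subseteq\min J$, $x\in H_J$ and $a\in x$, the value $c(s,a)$ is the same for all $s\in\Theta\langle H\rangle$ with $s\cap[0,\max J]=t\cup x$. Call it $c_t(x,a)$, using any colour if there is no such $s$. Then
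\[
c^J(x,a):=\seq{c_t(x,a)}{t\subseteq\min J}
\]
defines an $e(\min J)$-colouring. By the choice of $F_1$ there are $v^*_J\in F'(\min J)$ with $v^*_J\subseteq v_J$ and edges $G_L\in\cG_L\restr P_L$ for $L\in v^*_J$ such that $c^J$ is predictable on $F(\min J)\langle G\restr v^*_J\rangle$ with respect to $v^*_J$.

Now $v:=\bigcup_{J\in v'}v^*_J$ belongs to $\Sigma'$. If $s\in\Sigma\langle G\rangle$ meets $J\in v'$, then $s\cap J\in F(\min J)\langle G\restr v^*_J\rangle\subseteq H_J$. Thus $\Sigma\langle G\rangle\subseteq\Theta\langle H\rangle$, and $c(\cdot,-1)$ is constant on $\Sigma\langle G\rangle$. Finally, suppose that $s,s'\in\Sigma\langle G\rangle$ agree on $[0,\max L]$, where $L\in v_J^*$, and let $a\in s\cap L$. With $t:=s\cap\min J$ we obtain
\[
c(s,a)=c_t(s\cap J,a)=c_t(s'\cap J,a)=c(s',a).\qedhere
\]
\end{proof}

\begin{definition}
Let $g\in\baire$. An interval $J$ is \emph{$g$-long} iff $g(\min J)\leq\max J$. A scheme $\fL$ on $K$ \emph{captures} $g$ iff the set of $g$-long intervals of $K$ is $\fL$-positive. It is \emph{generic} over a model $N$ iff it captures every $g\in N\cap\baire$.
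\end{definition}

\begin{lemma}\label{LEM_Absorb}
Let $N$ be a model and $\fS\in N$ a scheme on $I$. There is a scheme $\fL$, generic over $N$, with the following property. If $\cW\in N$ is a set of finite subsets of $I$ and every $\fS$-positive set contains a member of $\cW$, then some shape in $\fL[\fS]_N$ is stronger than $\cW$.
\end{lemma}

\begin{proof}
Enumerate $\fS$ in $N$ and choose $F\in N\cap{}^\omega\fS$ such that $F(m)$ is stronger than the first $m$ shapes. Given $\cW$ as above, call a nonempty finite chain $u$ sufficient iff $\bigcup_{J\in u}w_J$ contains a member of $\cW$ for every choice of chains $w_J\in F(\min J)$ inside $J$. For an infinite chain in place of $u$ every such union is $\fS$-positive. So by K\"onig's lemma every infinite chain has a sufficient initial segment, and the shortest ones form a front $\Phi_\cW$.

Let $\fF$ be a closed set containing all $\Phi_\cW$. Choose a partition $K$ such that for each $g\in N$ almost all of its intervals are $g$-long. Split $K$ into consecutive blocks such that the $l$-th block contains members of the first $l$ fronts in $\fF$. The localization $\fL$ of $\fF$ is generic over $N$. If $\Theta\in\fL$ is a subset of $\Phi_\cW$, then $\Theta[F]$ is stronger than $\cW$.
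\end{proof}

\subsection{Unbounded systems}

The following objects will be preserved along our iteration.

\begin{definition}
A \emph{system} is a sequence $\seq{\fL_k}{k\in S}$ of schemes, on possibly different partitions, where $S\subseteq\omega_1$ is stationary. It is \emph{unbounded} iff for every $g\in\baire$ the set of all $k\in S$ such that $\fL_k$ does not capture $g$ is nonstationary.
\end{definition}

Recall that ccc forcing preserves stationary subsets of $\omega_1$. Limit stages are handled by the usual argument for unbounded families, compare \cite{JS}.

\begin{lemma}\label{LEM_Limit}
Let $\seq{\PP_\alpha}{\alpha\leq\delta}$ be a finite support iteration of ccc forcings, where $\delta$ is a limit. If a system is forced to be unbounded by every $\PP_\alpha$ with $\alpha<\delta$, then it is forced to be unbounded by $\PP_\delta$.
\end{lemma}

\begin{proof}
If $\delta$ has uncountable cofinality, every real appears at an earlier stage. So let $\delta=\sup_n\delta_n$, let $\dot g$ be a name for an element of $\baire$ and let $\mathbf{G}$ be generic. Let $T_n\in V[\mathbf{G}_{\delta_n}]$ be the set of $k\in S$ for which there are $\Theta\in\fL_k$ and a condition in $\mathbf{G}_{\delta_n}$ forcing that no member of $\Theta$ consists of $\dot g$-long intervals. If $\fL_k$ does not capture the value of $\dot g$, then $k\in\bigcup_nT_n$.

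In $V[\mathbf{G}_{\delta_n}]$ choose $g_n\in\baire$ such that each of its finite initial segments is forced to be an initial segment of $\dot g$ by some condition of the quotient forcing. For $k\in T_n$ the scheme $\fL_k$ does not capture $g_n$. So every $T_n$ is nonstationary, and so is their union.
\end{proof}

\section{Main Results}\label{SEC_Main}

\subsection{Large sets}

A scheme measures sets of intervals. To measure subsets of $\omega$ we also prescribe how much of each interval they have to contain.

\begin{definition}
A \emph{frame} on a partition $I$ is a nonempty countable set $\cC$ of functions $D$ on $I$, with $D(J)\subseteq\mathcal{P}(J)\setminus\{\emptyset\}$, such that for all $D,D'\in\cC$ there is $D''\in\cC$ with the following property. Whenever $J\in I$ and a set $x\in D''(J)$ is split into at most $r_1(J)$ classes, one class contains both a member of $D(J)$ and a member of $D'(J)$.

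Let $\fS$ be a scheme on $I$. For $D\in\cC$ and $\Sigma\in\fS$, a \emph{$(D,\Sigma)$-array} is a set $\bigcup_{J\in u}x_J$ with $u\in\Sigma$ and $x_J\in D(J)$. A set $E\subseteq\omega$ is \emph{positive} (for $\cC$ and $\fS$) iff it contains a $(D,\Sigma)$-array for all $D\in\cC$ and $\Sigma\in\fS$. Otherwise it is \emph{null}.
\end{definition}

The \emph{trivial frame} on $I_*$ consists of the function $D(J)=\{J\}$. For this frame, positive just means $\fS$-positive.

For any two pairs $(D,\Sigma)$ and $(D',\Sigma')$ there is a third pair such that, whenever one of its arrays is split into two classes, one class contains arrays for both given pairs. This follows from the definition of a frame and Remark~\ref{REM_Pigeon}. Hence, the null sets are closed under finite unions. Finite sets are null, and a null set remains null if the scheme is enlarged. The trace of a positive set is $\fS$-positive. Every $\subseteq^*$-decreasing $\omega$-sequence of positive sets has a positive pseudo-intersection, obtained by choosing one array for each pair.

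\begin{definition}
Let $\A$ be a mad family. A set $E$ is \emph{large} (for $\cC$, $\fS$ and $\A$) iff $E\setminus C$ is positive for all $C\in\cI(\A)$. A \emph{witness} for $E$ is a sequence $\seq{P_l}{l<\omega}$ of positive subsets of $E$ such that for every $A\in\A$ the set $A\cap P_l$ is null for almost all $l$.
\end{definition}

If a large set is split into two pieces, then one of them is large. A \emph{$\Sigma$-transversal of $E$} is a transversal $x\subseteq E$ of $I$ with $\tr_I(x)\in\Sigma$. Part (4) of the next lemma uses the combinatorial forcing of \cite{GP}, in the spirit of \cite{Mathias}.

\begin{lemma}\label{LEM_Large}
Fix a mad family $\A$, and a frame $\cC$ and a scheme $\fS$ on $I$.
\begin{enumerate}
\item Every large set has a witness. If $X\cap P_l$ is positive for infinitely many terms $P_l$ of a witness, then $X$ is large.
\item Every $\subseteq^*$-decreasing $\omega$-sequence of large sets has a large pseudo-intersection.
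\item If $E$ is large, $\Sigma\in\fS$ and $c$ is a $d$-colouring, then there is a large $E'\subseteq E$ such that $c$ is predictable on the $\Sigma$-transversals of $E'$.
\item If $E$ is large and $\cZ\subseteq[\omega]^{<\omega}$, then there is a large $E'\subseteq E$ such that either
\begin{enumerate}[(a)]
\item no transversal $Y\subseteq E'$ contains a member of $\cZ$, or
\item every transversal $Y\subseteq E'$ with $\fS$-positive trace contains a member of $\cZ$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $E$ be large. If $A\cap E$ is positive for infinitely many $A\in\A$, use countably many of these intersections. Otherwise remove the finitely many such $A$ from $E$ and let every $P_l$ be the remainder. For the second assertion let $C\in\cI(\A)$ and choose $l$ such that $X\cap P_l$ is positive and $C\cap P_l$ is null. Then $X\setminus C$ is positive.

(2) Let $\seq{E_n}{n<\omega}$ be the sequence. Given $A_0,\dots,A_{l-1}\in\A$, choose a positive pseudo-intersection $P_l$ which is contained in $\bigcap_{n\leq l}E_n$ and disjoint from these sets. If $P_l$ is large, we are done. Otherwise there is $A_l\in\A$ such that $A_l\cap P_l$ is positive. If the process never stops, then $\bigcup_l(A_l\cap P_l)$ is a large pseudo-intersection.

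(3) Call an array good iff $c$ is predictable on its $\Sigma$-transversals, and say that it has colour $e$ iff moreover $c(x,-1)=e$ for all of them. We first show that a positive set $P$ contains a good $(D,\Sigma')$-array for every pair $(D,\Sigma')$. Take $D''$ from the definition of a frame and $\Sigma''$ from (S3), and let $w$ be the trace of a $(D'',\Sigma'')$-array in $P$. For $J\in w$ the hypergraph with the edges $\set{\{a\}}{a\in x}$, where $x\in D(J)$ and $x\subseteq P$, is $r_1(J)$-Ramsey. Now $w\to(\Sigma')^\Sigma_d$ gives the array.

The pairs are directed and there are finitely many colours. So there is one colour in which $P$ contains arrays for all pairs, and by (S2) they occur arbitrarily far out. Apply this to the terms $P_l$ of a witness for $E$. The same colour $e$ works for infinitely many $l$. For each such $l$ and each pair choose an array of colour $e$ in $P_l$. Place these countably many arrays so far apart that their traces are disjoint and no member of $\Sigma$ meets two of the traces. Their union is large by (1) and is as required.

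(4) Say that $X$ accepts $t\in[\omega]^{<\omega}$ iff $t\cup Y$ contains a member of $\cZ$ for every transversal $Y\subseteq X$ with $\fS$-positive trace. This passes to almost subsets of $X$ and to supersets of $t$. By (2) there is a large $E_0\subseteq E$ such that for every $t$, either $E_0$ accepts $t$, or no large subset of $E_0$ does. In the second case we call $t$ rejected. If $E_0$ accepts $\emptyset$, then (b) holds. So assume that $\emptyset$ is rejected.

By (2) and (3) there is a large $E_1\subseteq E_0$ such that for all $t$ and all $\Sigma\in\fS$, the truth value of ``$t\cup x$ is rejected'' is the same for all $\Sigma$-transversals $x$ of $E_1$ which lie far enough out. If $t$ is rejected, this value is ``true''. Indeed, otherwise every transversal $Y\subseteq E_1$ with $\fS$-positive trace contains some $x$ such that $E_0$ accepts $t\cup x$. Then $t\cup Y=t\cup x\cup Y$ contains a member of $\cZ$, so $E_1$ accepts $t$, which is impossible.

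Fix a witness for $E_1$. Choose arrays $y_0,y_1,\dots$ with disjoint traces, one for each pair $(D,\Sigma)$ inside each term of the witness. By the previous paragraph, if $y_n$ is chosen far enough out, all transversals contained in $y_0\cup\dots\cup y_n$ are rejected. A rejected set contains no member of $\cZ$. So the large set $\bigcup_ny_n$ satisfies (a).
\end{proof}

\subsection{Ultrafilters under $\CH$}

Until the end of Section~\ref{SECSUB_Step} we assume $\CH$ in the ground model $V$, and fix a mad family $\A$ and an enumeration of $H(\omega_1)$ in type $\omega_1$.

Let $\cC$ be a frame on $I$. A \emph{large pair} over $\cC$ is a pair $(\fS,E)$ such that $\fS$ is a scheme on $I$ and $E$ is large for $\cC$ and $\fS$. A large pair $(\fS',E')$ \emph{extends} $(\fS,E)$ iff $\fS\subseteq\fS'$ and $E'\subseteq^*E$.

\begin{definition}
A \emph{tower} over $\cC$ is a sequence $\seq{(\fS_i,E_i,N_i)}{i<\eta}$, where $\eta\leq\omega_1$, with the following properties. We write $N_{<i}:=\bigcup_{j<i}N_j$.
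\begin{enumerate}[label=(T\arabic*)]
\item Each $(\fS_i,E_i)$ is a large pair over $\cC$ which extends the earlier ones.
\item The $N_i$ form an increasing sequence of models. $N_i$ contains $\cC$, $\fS_i$, $E_i$, a witness for $E_i$ with respect to $\fS_i$, and the $i$-th element of $H(\omega_1)$.
\item For $i>0$ we have $\fS_i=\bigcup_{j<i}\fL[\fS_j]_{N_{<i}}$ for some scheme $\fL$. We say that $\fL$ is \emph{used} at step $i$.
\item If $i=j+1$, then $\fL$ is given by Lemma~\ref{LEM_Absorb} for $\fS_j$ and $N_j$. For every $X\subseteq\omega$ in $N_j$, the set $E_i$ is almost contained in $X$ or in its complement. For all $\Sigma\in\fS_i$ and all $c,\cZ\in N_j$, it is almost contained in sets $E'$ as in Lemma~\ref{LEM_Large}(3) and (4), for the scheme $\fS_i$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{LEM_Extend}
Consider a tower of countable length $i>0$ and a scheme $\fL$ which is generic over $N_{<i}$. Then $\fS:=\bigcup_{j<i}\fL[\fS_j]_{N_{<i}}$ is a scheme, and some large pair $(\fS,E)$ extends all $(\fS_j,E_j)$.
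\end{lemma}

\begin{proof}
Write $N=N_{<i}$. The union is increasing, so $\fS$ is a scheme by Lemma~\ref{LEM_Composition}. Let $P\in N$ be positive for $\fS_j$, let $D\in\cC$ and let $F\in N\cap{}^\omega\fS_j$. There is $g\in N$ such that for every $m$ the set $P$ contains a $(D,F(m))$-array whose trace lies inside $[m,g(m)]$. Since $\fL$ captures $g$, the set $P$ contains a $(D,\Theta[F])$-array for every $\Theta\in\fL$. Thus, $P$ is positive for $\fL[\fS_j]_N$.

Consequently the witness for $E_j$ in $N_j$ is also a witness with respect to $\fL[\fS_j]_N$, and $E_j$ is large for this scheme. As the sets $E_j$ are $\subseteq^*$-decreasing, each of them is large for $\fS$. Now apply Lemma~\ref{LEM_Large}(2).
\end{proof}

So at a limit step we may use any scheme which is generic over $N_{<i}$, and such schemes exist by Lemma~\ref{LEM_Absorb}. At a successor step we shrink $E$ by Lemma~\ref{LEM_Large} to meet the countably many requirements of (T4). After that we are still free to pass to a large subset.

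Fix a tower of length $\omega_1$. The sets $E_i$ and the cofinite sets generate an ultrafilter $\cU$. It is a P-point, and its members are large for every $\fS_i$. In particular $\cU\cap\cI(\A)=\emptyset$. For every colouring $c$ and every $\Sigma\in\bigcup_i\fS_i$, there is a member of $\cU$ on whose $\Sigma$-transversals $c$ is predictable.

\begin{lemma}\label{LEM_Ultra}
Let $\cZ_m\subseteq[\omega]^{<\omega}$ for $m<\omega$, and assume that every member of $\cU$ contains a transversal from each $\cZ_m$. Then there are $E\in\cU$, $j<\omega_1$ and $F\in N_j\cap{}^\omega\fS_j$ such that for all $m$, every $F(m)$-transversal of $E$ contains a member of $\cZ_m$.
\end{lemma}

\begin{proof}
Choose $i$ with $\seq{\cZ_m}{m<\omega}\in N_i$ and let $E:=E_{i+1}$. No member of $\cU$ satisfies Lemma~\ref{LEM_Large}(4a) for $\cZ_m$, so $E$ satisfies (4b). Let $\cW_m\in N_{i+1}$ be the set of finite $w\subseteq I$ such that every transversal $x\subseteq E$ with trace $w$ contains a member of $\cZ_m$. Every $\fS_{i+1}$-positive $Z\subseteq I$ contains a member of $\cW_m$. This is trivial if some interval of $Z$ misses $E$, and otherwise it follows from K\"onig's lemma. By (T4), some $F(m)\in\fS_{i+2}$ is stronger than $\cW_m$. By elementarity we may take $F\in N_{i+2}$.
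\end{proof}

\subsection{The forcing}

We keep the tower, the partition $I$ and the ultrafilter $\cU$. Our forcing is a modified finite support product of Mathias forcings for $\cU$.

\begin{definition}
A condition in $\QQ$ is a pair $p=(s_p,E_p)$, where $E_p\in\cU$ and $s_p$ is a function from a finite set $\Lambda_p\subseteq\omega\times\omega_1$ to $[\omega]^{<\omega}$ such that
\begin{enumerate}
\item the union of all values of $s_p$ is a transversal of $I$,
\item $s_p(n,\xi)\cap s_p(n',\xi')=\emptyset$ whenever $n\neq n'$.
\end{enumerate}
Let $q\leq p$ iff $\Lambda_q\supseteq\Lambda_p$, $E_q\subseteq E_p$ and $s_p(\lambda)\subseteq s_q(\lambda)\subseteq s_p(\lambda)\cup E_p$ for all $\lambda\in\Lambda_p$. In this case we put
\[
\new(q,p):=\bigcup_{\lambda\in\Lambda_p}\big(s_q(\lambda)\setminus s_p(\lambda)\big).
\]
\end{definition}

The \emph{layout} of $p$ is the set of pairs $(a,n)$ such that $a\in s_p(n,\xi)$ for some $\xi$. Two conditions with the same layout which agree on their common coordinates are compatible. By the $\Delta$-system lemma $\QQ$ is Knaster, and it has size $\aleph_1$. Let $X_{n,\xi}$ be the union of the sets $s_p(n,\xi)$ for $p$ in the generic filter. Each $X_{n,\xi}$ is an infinite pseudo-intersection of $\cU$, and hence almost disjoint from all members of $\A$.

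\begin{lemma}\label{LEM_Countable}
Let $\dot g$ be a name for an element of $\baire$ and let $\xi<\omega_1$. There are an ordinal $\gamma$ with $\xi<\gamma<\omega_1$ and a countable $\cU_0\subseteq\cU$ such that
\[
\QQ_0:=\set{q\in\QQ}{\Lambda_q\subseteq\omega\times\gamma,\ E_q\in\cU_0}
\]
has the following properties.
\begin{enumerate}
\item For all $q\in\QQ_0$, $m<\omega$ and $E\in\cU$ there is $q'\leq q$ in $\QQ_0$ which decides $\dot g(m)$ and satisfies $\new(q',q)\subseteq E$.
\item For every $p\in\QQ$ there is $q\in\QQ_0$ such that the following holds. If $q'\leq q$ is in $\QQ_0$ and $s_{q'}(\lambda)\subseteq s_q(\lambda)\cup E_p$ for all $\lambda\in\Lambda_p\cap\Lambda_q$, then $p$ and $q'$ have a common extension $r$ with $s_r\restr\Lambda_{q'}=s_{q'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an infinite $\gamma$, and $\cU_0\ni\omega$ closed under finite intersections, such that for every $m$ the set $\QQ_0$ contains a maximal antichain of $\QQ$ deciding $\dot g(m)$. For (1), let $r$ extend both $(s_q,E_q\cap E)$ and a member $r'$ of this antichain. Take $q':=(s_r\restr(\omega\times\gamma),E_q\cap E_{r'})$.

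For (2), let $E_q:=\omega$ and let $s_q$ agree with $s_p$ on $\Lambda_p\cap(\omega\times\gamma)$. Copy each remaining value $s_p(n,\zeta)$ to an unused coordinate in $\{n\}\times\gamma$. Then $q$ has the same layout as $p$. Given $q'$, let $s_r$ consist of $s_{q'}$ and the part of $s_p$ outside $\omega\times\gamma$, and let $E_r:=E_p\cap E_{q'}$.
\end{proof}

\begin{lemma}\label{LEM_Preserve}
Let $\seq{\fL_k}{k\in S}$ be a system such that $\fL_k$ is used at step $k$ of the tower for all but nonstationarily many $k\in S$. Then $\QQ$ forces that this system is unbounded.
\end{lemma}

\begin{proof}
Given $\dot g$, enumerate a set $\QQ_0$ from Lemma~\ref{LEM_Countable} as $\set{q_l}{l<\omega}$. Let $\cZ_m$ be the set of all nonempty finite transversals $x$ such that for every $l\leq m$ there is $l'\leq\max x$ with
\[
q_{l'}\leq q_l,\qquad \new(q_{l'},q_l)\subseteq x,\qquad q_{l'}\Vdash\dot g(m)\leq\max x.
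\]
This set is closed upwards among the finite transversals. Every $E\in\cU$ contains a member of it: apply Lemma~\ref{LEM_Countable}(1) to $q_0,\dots,q_m$ with successive tails of $E$, and add a sufficiently large point of $E$. Let $E$, $j$ and $F$ be given by Lemma~\ref{LEM_Ultra}.

It suffices to show that $\fL_k$ is forced to capture $\dot g$ whenever $k>j$ and $\fL_k$ is used at step $k$. Let $\Theta\in\fL_k$ and $p\in\QQ$, and let $q_l$ be given for $p$ by Lemma~\ref{LEM_Countable}(2). By (S2) we may assume that all members of $\Theta$ lie above $l$. Since $\Theta[F]\in\fS_k$, the trace of $E\cap E_p$ contains a member $\bigcup_{J\in u}w_J$ of $\Theta[F]$. For $J\in u$ choose a transversal $x_J\subseteq E\cap E_p$ with trace $w_J$. Then $x_J\subseteq J$ and $x_J\in\cZ_{\min J}$.

Start with $q_l$ and pass through the intervals $J\in u$ from left to right. On reaching $J$, the current condition has index at most $\min J$. So it has an extension of index at most $\max J$ which forces that $J$ is $\dot g$-long and whose new points lie in $x_J\subseteq E_p$. The last condition is compatible with $p$ and forces that $u$ consists of $\dot g$-long intervals.
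\end{proof}

The second coordinate $\xi$ serves to keep most of the sets $X_{n,\xi}$ out of the ideal of the final mad family.

\begin{definition}
Let $\mathbf{G}$ be $\QQ$-generic over $V$. A \emph{continuation} is a pair $(W,\A^*)$ such that $W$ is an extension of $V[\mathbf{G}]$ by a Knaster forcing, $\A^*\in W$, and
\[
(H(\omega_1)^V,\in,\A)\prec(H(\omega_1)^W,\in,\A^*).
\]
\end{definition}

Then $\A^*$ is a mad family in $W$ which contains $\A$.

\begin{lemma}\label{LEM_Columns}
Let $\fT\in V$ be a scheme on $I_*$ whose shapes consist of transversals of $I$. Assume that all members of $\cU$ are large for the trivial frame, $\fT$ and $\A$. Let $(W,\A^*)$ be a continuation and $n<\omega$. Then for all but countably many $\xi$, the set $X_{n,\xi}$ is large for the trivial frame, $\fT$ and $\A^*$.
\end{lemma}

\begin{proof}
In this proof positive and null refer to $\fT$. Suppose that for uncountably many $\xi$ there is a finite $R_\xi\subseteq\A^*$ such that $X_{n,\xi}\setminus\bigcup R_\xi$ is null. We may assume that the $R_\xi$ form a $\Delta$-system. Let $C$ be the union of its root. By almost disjointness, $(X_{n,\xi}\cap X_{n,\zeta})\setminus C$ is null for any two of these indices. Choose pairwise disjoint pairs $\pi_\alpha$ of them for $\alpha<\omega_1$, and let $Y_\alpha:=\bigcap_{\xi\in\pi_\alpha}X_{n,\xi}$.

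Each set $E_\alpha$ of the tower has a witness in $V$ with respect to $\fT$, and by elementarity this is a witness with respect to $\A^*$ as well. So there is a positive $P_\alpha\subseteq E_\alpha$ in $V$ such that $P_\alpha\cap C$ is null. For all $\alpha$ in an uncountable set $T$, one shape shows that both $Y_\alpha\setminus C$ and $P_\alpha\cap C$ are null. By Remark~\ref{REM_Pigeon} there is $\Sigma\in\fT$ such that
\begin{equation}\label{EQ_Gap}
Y_\alpha\cap P_\beta\text{ contains no member of }\Sigma,\quad\text{for all }\alpha,\beta\in T.
\end{equation}

An uncountable family of disjoint pairs $\pi_\alpha$ and positive sets $P_\alpha\subseteq E_\alpha$ from $V$ with property \eqref{EQ_Gap} exists already in $V[\mathbf{G}]$. Indeed, work below a condition of the Knaster forcing which forces all of the above. For uncountably many $\alpha$ choose a condition which forces $\alpha\in T$ and decides $\pi_\alpha$ and $P_\alpha$, and pass to an uncountable set of pairwise compatible conditions. The decided values are as required.

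Now argue in the same way in $V$. We obtain uncountably many $p_\alpha\in\QQ$ which force \eqref{EQ_Gap} and $\alpha\in T$, decide $\pi_\alpha$ and $P_\alpha$, and satisfy $\{n\}\times\pi_\alpha\subseteq\Lambda_{p_\alpha}$. We may assume that they have the same layout and that the $\Lambda_{p_\alpha}$ form a $\Delta$-system on whose root they agree. In particular the pairs $\pi_\alpha$ are disjoint. Choose $\alpha$ such that $\{n\}\times\pi_\alpha$ misses the root, and $\beta\neq\alpha$ such that $E_\beta\subseteq^*E_{p_\alpha}$. There is $x\in\Sigma$ with $x\subseteq P_\beta\cap E_{p_\alpha}$ which avoids all intervals of $I$ occurring in the layout. Take the natural common extension of $p_\alpha$ and $p_\beta$, and add $x$ at both coordinates in $\{n\}\times\pi_\alpha$. These coordinates are not in $\Lambda_{p_\beta}$, so the result still extends both conditions. It forces $x\subseteq Y_\alpha\cap P_\beta$, contradicting \eqref{EQ_Gap}.
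\end{proof}

\subsection{The successor step}\label{SECSUB_Step}

\begin{proposition}\label{PROP_Step}
Assume $\CH$ and let $\A$ be a mad family. Let $\mathscr{S}$ be a set of at most $\aleph_1$ unbounded systems and let $S\subseteq\omega_1$ be stationary. Suppose that $S$ and the domains of these systems have pairwise countable intersections. Then there is a tower whose forcing $\QQ$ forces the following.
\begin{enumerate}
\item Every system in $\mathscr{S}$ is unbounded.
\item There is an unbounded system $\mathbf{L}$ with domain contained in $S$ such that, for every continuation $(W,\A^*)$ in which $\mathbf{L}$ is unbounded, $\A^*$ is not weakly tight.
\end{enumerate}
\end{proposition}

\begin{proof}
After removing a countable set from the domain of each system in $\mathscr{S}$, we may assume that these domains are disjoint from each other and from $S$. Our tower will obey the following rule. If $k$ is a limit ordinal in the domain of a system in $\mathscr{S}$, and the $k$-th scheme of this system is generic over $N_{<k}$, then this scheme is used at step $k$. Lemma~\ref{LEM_Extend} allows us to do so. Each $N_j$ is countable, so by unboundedness and a diagonal intersection the rule applies to all but nonstationarily many $k$ in each domain. Hence, (1) will follow from Lemma~\ref{LEM_Preserve}.

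Call a large pair $(\fS,E)$ over a frame on $I$ \emph{rich} iff there is $B\in\A$ such that
\[
E\cap\sat_I(B\cap E)\text{ is large for this frame and }\fS.
\]
We distinguish two cases.

\medskip
\noindent\textbf{Case 1:} \emph{Over every frame, every large pair has an extension which is not rich.}

We build a tower over the trivial frame, starting with the trivial scheme and $E_0=\omega$. Besides the rule above we only specify the steps at limit ordinals $k\in S$. Choose a scheme $\fL$, on a partition $K_k$, which is generic over $N_{<k}$, and let $E$ be given by Lemma~\ref{LEM_Extend}. Let $\mathcal{F}_k$ be the set of all $F\in N_{<k}$ which map $\omega$ into some $\fS_j$ with $j<k$. For $F\in\mathcal{F}_k$ and $J\in K_k$ put
\[
D_F(J):=\set{x\in F(\min J)}{x\subseteq J}.
\]
By (S2), (S3) and Remark~\ref{REM_Pigeon}, $\cC_k:=\set{D_F}{F\in\mathcal{F}_k}$ is a frame on $K_k$. The $(D_F,\Theta)$-arrays are exactly the members of $\Theta[F]$. So for any scheme $\fL'$ on $K_k$, a set is positive for $\cC_k$ and $\fL'$ iff it is positive for the trivial frame and $\bigcup_{j<k}\fL'[\fS_j]_{N_{<k}}$. In particular, $(\fL,E)$ is a large pair over $\cC_k$. Let $(\fL_k,E_k)$ be an extension of it which is not rich. By the same equivalence we may continue the tower with $E_k$, using $\fL_k$ at step $k$.

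Let $\mathbf{L}$ be the sequence of these schemes $\fL_k$. It is unbounded in $V[\mathbf{G}]$ by Lemma~\ref{LEM_Preserve}. We show that there is no continuation $(W,\A^*)$ at all in which $\mathbf{L}$ is unbounded. Assume otherwise and work in $W$.

Since $\A^*$ is mad, there is $B\in\A^*$ such that $Y:=B\cap X_{0,0}$ is infinite. For each $j<\omega_1$, Lemma~\ref{LEM_Columns} gives a set $X_{0,\xi}$ which is large for $\fS_j$ and $\A^*$. Let $\seq{P_{j,l}}{l<\omega}$ be a witness for it. For $F\in V\cap{}^\omega\fS_j$ and $l<\omega$ choose a function $g_{j,F,l}$ such that for every $m$, the interval $[m,g_{j,F,l}(m)]$ meets $Y$ and contains a subset of $P_{j,l}$ belonging to $F(m)$. By unboundedness and a diagonal intersection there is a limit $k\in S$ such that $\fL_k$ captures $g_{j,F,l}$ whenever $j<k$, $F\in N_{<k}$ and $l<\omega$.

We claim that $R:=E_k\cap\sat_{K_k}(B\cap E_k)$ is large for $\cC_k$, $\fL_k$ and $\A^*$. Let $C\in\cI(\A^*)$ and $F\in\mathcal{F}_k$, say $F:\omega\to\fS_j$ with $j<k$. Choose $l<\omega$ and $\Sigma\in\fS_j$ such that $C\cap P_{j,l}$ contains no member of $\Sigma$. Choose $F'\in N_{<k}\cap{}^\omega\fS_j$ such that whenever a member of $F'(m)$ is split into two classes, one class contains members of both $F(m)$ and $\Sigma$. Then every $g_{j,F',l}$-long interval $J\in K_k$ meets $Y$, and $P_{j,l}\setminus C$ contains a member of $D_F(J)$. Both $Y$ and $P_{j,l}$ are almost contained in $E_k$. So for almost all of these intervals $J$, the set $R\setminus C$ contains a member of $D_F(J)$. As these intervals form an $\fL_k$-positive set, the claim follows.

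Thus $(\fL_k,E_k)$ is rich with respect to $\A^*$. By elementarity it is rich with respect to $\A$, contrary to its choice.

\medskip
\noindent\textbf{Case 2:} \emph{Over some frame $\cC$, on a partition $I$, there is a large pair all of whose extensions are rich.}

We build a tower over $\cC$ which starts with this pair. At every successor step, after meeting the requirements of (T4) with a set $E$, we use richness and pass to a large set of the form $E\cap\sat_I(B\cap E)$. This ensures:
\begin{equation}\label{EQ_Rich}
\text{For every } E\in\cU \text{ there is } B\in\A \text{ with } \sat_I(B\cap E)\in\cU.
\end{equation}

Fix a name $\dot g$ for an element of $\baire$ and $\xi<\omega_1$, and let $\QQ_0$ be given by Lemma~\ref{LEM_Countable}. The first claim says that some coordinates of a condition can be extended inside a member of $\cU$ while the others are extended inside a member of $\A$. This is the reason for working with predictable colourings.

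\medskip
\noindent\textbf{Claim 1.} \emph{There is $B\in\A$ such that for all $q\in\QQ_0$, $m,n_0<\omega$ and $E\in\cU$, some $q'\leq q$ in $\QQ_0$ decides $\dot g(m)$ and satisfies, for all $(n,\zeta)\in\Lambda_q$,}
\[
s_{q'}(n,\zeta)\setminus s_q(n,\zeta)\subseteq
\begin{cases}
E & \text{if } n<n_0,\\
B & \text{if } n\geq n_0.
\end{cases}
\]

Fix a triple $(q,m,n_0)$. By Lemmas~\ref{LEM_Countable}(1) and~\ref{LEM_Ultra} there are $\Sigma\in\bigcup_i\fS_i$ and $E'\in\cU$ such that for every $\Sigma$-transversal $x$ of $E'$ we may choose $q_x\leq q$ in $\QQ_0$ which decides $\dot g(m)$ and has $\new(q_x,q)\subseteq x$. Call a point of $x$ \emph{marked} iff it lies in $s_{q_x}(n,\zeta)$ for some $n\geq n_0$ and some $\zeta$. Let $c(x,a):=1$ if the least point of $x$ above $a$ exists and is marked, and $c(x,a):=0$ otherwise. Shrinking $E'$ within $\cU$, we may assume that $c$ is predictable on the $\Sigma$-transversals of $E'$.

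There are only countably many triples. Let $E^*\in\cU$ be almost contained in all the corresponding sets $E'$, and choose $B$ for $E^*$ by \eqref{EQ_Rich}.

Now let $q,m,n_0$ and $E$ be given, with $\Sigma$ and $E'$ as above. The set $E\cap E'\cap\sat_I(B\cap E')$ is in $\cU$, so its trace contains some $w\in\Sigma$. Every $J\in w$ meets both $E\cap E'$ and $B\cap E'$. Consider the transversals of $E'$ with trace $w$. By predictability, whether the point in $J$ is marked depends only on the points in the earlier intervals of $w$. So we can build such a transversal $x$ from left to right, taking the point in $J$ from $B$ if it is going to be marked, and from $E$ otherwise. By clause (2) in the definition of $\QQ$, a point of $s_{q_x}(n,\zeta)$ with $n<n_0$ is not marked. Hence, $q':=q_x$ proves Claim~1.

\medskip
In the extension, call a finite chain $w$ \emph{$(\xi,B)$-sealed} iff
\[
X_{n,\xi}\cap J'\subseteq B\quad\text{whenever } J<J' \text{ are in } w \text{ and } n\in J.
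\]

\noindent\textbf{Claim 2.} \emph{Let $B$ be as in Claim~1, let $\Phi\in V$ be a front and $m<\omega$. Then $\QQ$ forces that some member of $\Phi$ above $m$ is $(\xi,B)$-sealed and consists of $\dot g$-long intervals.}

\medskip
Given $p\in\QQ$, choose $n_0\geq m$ with $\Lambda_p\subseteq n_0\times\omega_1$, and let $q_0$ be given for $p$ by Lemma~\ref{LEM_Countable}(2). Put $m_0:=n_0$. If $q_l$ and $m_l$ are defined, apply Claim~1 to $q_l$, $m_l$, $n_0$ and $E_p$ to get $q'$. Choose $m_{l+1}>m_l$ larger than the value decided for $\dot g(m_l)$ and larger than all points in the values of $s_{q'}$. Let $J_l:=[m_l,m_{l+1})$. Obtain $q_{l+1}\in\QQ_0$ from $q'$ by adding the missing coordinates $(n,\xi)$ with $n\in J_l$, with empty values.

There is $t$ with $w:=\set{J_l}{l<t}\in\Phi$. Take a common extension of $p$ and $q_t$ as in Lemma~\ref{LEM_Countable}(2), and remove all numbers below $m_t$ from its second component. The resulting condition forces that all intervals of $w$ are $\dot g$-long, and that $X_{n,\xi}\cap m_t=s_{q_t}(n,\xi)$ for $l<t$ and $n\in J_l$. The points of $s_{q_t}(n,\xi)\setminus m_{l+1}$ were added after $q_{l+1}$, so they lie in $B$. This proves Claim~2.

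\medskip
Fix in $V$ a closed set $\fF$ of fronts which contains the front of all two-element chains, and split $S$ into disjoint stationary sets $S_\xi$ for $\xi<\omega_1$. In $V[\mathbf{G}]$ we still have $\CH$. Choose there functions $g_k$ for $k<\omega_1$ such that every $g\in\baire$ satisfies $g\leq^*g_k$ for all sufficiently large $k$.

Let $k\in S_\xi$. By Claim~2 there are $B_k\in\A$ and $(\xi,B_k)$-sealed chains $w_0<w_1<\dots$ of $g_k$-long intervals such that every front in $\fF$ has infinitely many of them as members. Extend $\bigcup_lw_l$ to a partition. Split it into blocks by taking the chains $w_l$ and making every other interval a block by itself. Let $\fL_k$ be the localization of $\fF$ to these blocks. It captures every $g\leq^*g_k$, so $\mathbf{L}:=\seq{\fL_k}{k\in S}$ is unbounded.

Let $(W,\A^*)$ be a continuation in which $\mathbf{L}$ is unbounded. By Lemma~\ref{LEM_Columns} for the trivial scheme, there is $\xi$ such that $X_{n,\xi}\notin\cI(\A^*)$ for all $n$. Suppose that for some $A\in\A^*$ the set
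\[
Z:=\set{n<\omega}{A\cap X_{n,\xi}\text{ is infinite}}
\]
is infinite. Choose $g$ such that for every $m$ the interval $[m,g(m)]$ meets $Z$ and meets $A\cap X_{n,\xi}$ for all $n\in Z\cap m$. There is $k\in S_\xi$ such that $\fL_k$ captures $g$. So arbitrarily far out there are $g$-long intervals $J<J'$ in the same block, and this block is $(\xi,B_k)$-sealed. For $n\in Z\cap J$ we get
\[
\emptyset\neq A\cap X_{n,\xi}\cap J'\subseteq B_k.
\]
Therefore $A\cap B_k$ is infinite, and so $A=B_k\in\A$. But the members of $\A$ are almost disjoint from every $X_{n,\xi}$, a contradiction. Thus, the sequence $\seq{X_{n,\xi}}{n<\omega}$ shows that $\A^*$ is not weakly tight.
\end{proof}

\subsection{The iteration}

\begin{theorem}\label{THM_Main}
Assume $V=L$. There is a ccc forcing extension in which $\fb=\aleph_1$, $\fs=\fa=\covM=\fc=\aleph_2$ and no mad family is weakly tight.
\end{theorem}

\begin{proof}
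By $\diamondsuit$ there are stationary sets $S_\alpha\subseteq\omega_1$ for $\alpha<\omega_2$ with pairwise countable intersections. Fix also a diamond sequence on the ordinals below $\omega_2$ of cofinality $\omega_1$. We define a finite support iteration $\seq{\PP_\alpha,\dot\QQ_\alpha}{\alpha<\omega_2}$ of Knaster forcings of size $\aleph_1$, and write $V_\alpha$ for the extension by $\PP_\alpha$. For $\alpha<\omega_2$ the model $V_\alpha$ satisfies $\CH$. At stage $\alpha$ we have systems $\mathbf{L}_\beta\in V_{\beta+1}$ for $\beta<\alpha$, with domain contained in $S_\beta$, all of which are unbounded in $V_\alpha$.

If the diamond sequence at $\alpha$ codes a $\PP_\alpha$-name for a mad family, let $\A_\alpha$ be this family. Otherwise let $\A_\alpha$ be any mad family of $V_\alpha$. Apply Proposition~\ref{PROP_Step} in $V_\alpha$ to $\A_\alpha$, $\set{\mathbf{L}_\beta}{\beta<\alpha}$ and $S_\alpha$ to obtain $\QQ_\alpha$ and $\mathbf{L}_\alpha$. By the proposition and Lemma~\ref{LEM_Limit}, every $\mathbf{L}_\beta$ remains unbounded at all later stages, including the final model $W:=V_{\omega_2}$.

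Let $\dot\A$ be a name for a mad family, with value $\A^*$ in $W$. By $\CH$ and the diamond sequence, there is a countably closed $M\prec H(\theta)$ of size $\aleph_1$, for some large $\theta$, which contains $\dot\A$ and the iteration and is such that $\dot\A\cap M$ is guessed at $\delta:=M\cap\omega_2$. The hereditarily countable sets in the generic extension of $M$ are exactly those of $V_\delta$. Hence $\A_\delta=\A^*\cap V_\delta$ and
\[
(H(\omega_1)^{V_\delta},\in,\A_\delta)\prec(H(\omega_1)^W,\in,\A^*).
\]
The iteration after stage $\delta$ is Knaster, so $(W,\A^*)$ is a continuation for $V_\delta$, $\A_\delta$ and $\QQ_\delta$. As $\mathbf{L}_\delta$ is unbounded in $W$, the family $\A^*$ is not weakly tight.

It remains to compute the cardinal characteristics. Clearly $\fc\leq\aleph_2$, and the Cohen reals added at limit stages give $\covM=\aleph_2$. Every stage diagonalizes an ultrafilter, so $\fs=\aleph_2$. The ordinal $\delta$ above can be taken arbitrarily large and $\QQ_\delta$ destroys $\A_\delta$. So no mad family of $W$ lies in an intermediate model, and $\fa=\aleph_2$. Finally, for $k$ in the domain of $\mathbf{L}_0$ let $h_k(m):=\max J+1$, where $J$ is the interval containing $m$ in the partition of the $k$-th scheme. This scheme does not capture any $g\geq^*h_k$. Therefore the functions $h_k$ form an unbounded family, and $\fb=\aleph_1$.
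\end{proof}

\section{Indestructibility of mad families in the final model}\label{SEC_App}

\subsection{Unbounded reals}

The following argument is in the spirit of the characterizations of Miller-indestructibility in \cite{Hrusak} and \cite{BY}.

\begin{proposition}\label{PROP_Unbounded}
Assume that there is no weakly tight mad family. Then no mad family remains maximal in an extension which contains a real unbounded over the ground model.
\end{proposition}

\begin{proof}
Let $\A$ be mad. If $X\notin\cI(\A)$, then the infinite sets $A\cap X$ with $A\in\A$ form a mad family on $X$, which is not weakly tight. So we may recursively choose sets $X_t\notin\cI(\A)$ for $t\in{}^{<\omega}\omega$ such that $X_\emptyset=\omega$, $X_{t^\frown n}\subseteq X_t$, and for every $A\in\A$ and every $t$ the set $A\cap X_{t^\frown n}$ is infinite for only finitely many $n$. Then
\[
T_A:=\set{t\in{}^{<\omega}\omega}{A\cap X_t\text{ is infinite}}
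\]
is a finitely branching tree in the ground model. An unbounded real $f$ is a branch of none of these trees. Hence, any infinite pseudo-intersection of the sets $X_{f\restr n}$ is almost disjoint from all members of $\A$.
\end{proof}

\subsection{Sacks forcing}

It is known that $\covM=\fc$ yields a Sacks-indestructible mad family, see \cite{BY}. We check that the argument extends to the countable product $\Sacks$ of Sacks forcing. For $p\in\Sacks$ write $[p]:=\prod_n[p(n)]$. We use two results from \cite{FS}.
\begin{enumerate}
\item Every $\Sacks$-indestructible mad family is universally Sacks-indestructible.
\item For every $\Sacks$-name for an infinite subset of $\omega$, densely many conditions $p$ admit a continuous $g:[p]\to\baire$ with strictly increasing values such that $p$ forces the set to be $\ran g(\dot x)$, where $\dot x$ is the generic sequence. This is continuous reading of names together with \cite[Lemma~3.1]{FS}.
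\end{enumerate}

\begin{proposition}\label{PROP_Sacks}
If $\covM=\fc$, then there is a universally Sacks-indestructible mad family.
\end{proposition}

\begin{proof}
First, given $p\in\Sacks$ and fewer than $\fc$ dense open subsets of $[p]$, there is $q\leq p$ such that $[q]$ is contained in all of them. To see this, identify $[p]$ with ${}^\omega({}^\omega2)$. Approximate $q$ by finite sequences of nonempty finite antichains in ${}^{<\omega}2$, where an extension may lengthen the sequence and replaces each node by one or more of its extensions. Each approximation determines a clopen set. Treating the finitely many tuples of nodes one after another, we can move this set into any given dense open set. We can also split any node. Since $\covM=\fc$ is Martin's axiom for countable posets, we obtain $q$.

Enumerate in type $\fc$ all pairs $(p,g)$, where $g:[p]\to\baire$ is continuous with strictly increasing values. Start with a partition of $\omega$ into infinitely many infinite sets, and add at most one set at each step. Suppose that $(p,g)$ is considered and $\A'$ is the almost disjoint family built so far. For $A\in\A'$ the sets
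\[
K_{A,m}:=\set{x\in[p]}{A\cap\ran g(x)\subseteq m}
\]
are closed. Let $O_A$ be the union of their interiors in $[p]$.

If some $O_A$ is not dense, shrink $p$ so that all $K_{A,m}$ are nowhere dense, and choose $q\leq p$ such that $[q]$ misses all of them. Then $A\cap\ran g(x)$ is infinite for all $x\in[q]$, and we add nothing. Otherwise choose $q\leq p$ with $[q]\subseteq O_A$ for all $A\in\A'$. By compactness, $\bigcup_{x\in[q]}\ran g(x)$ is almost disjoint from every $A\in\A'$, and we add it to the family. In both cases, by $\Pi^1_1$-absoluteness $q$ forces that $\ran g(\dot x)$ has infinite intersection with a member of the family. By (2) the resulting family is mad and $\Sacks$-indestructible, and (1) finishes the proof.
\end{proof}

Theorem~\ref{THM_Main} and Propositions~\ref{PROP_Unbounded} and~\ref{PROP_Sacks} together give:

\begin{corollary}\label{COR_Main}
It is consistent, relative to $\ZFC$, that every forcing which adds an unbounded real destroys every mad family, while there is a universally Sacks-indestructible mad family. In this model there are no Miller-indestructible, no Cohen-indestructible and no tight mad families.
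\end{corollary}

Our method does not decide the existence problem for Sacks forcing. By Proposition~\ref{PROP_Sacks}, a negative answer to the following question would require a model of $\covM<\fc$.

\begin{question}
Does $\ZFC$ prove that there is a universally Sacks-indestructible mad family?
\end{question}

\begin{thebibliography}{99}

\bibitem{Brendle} J.~Brendle, \emph{Mob families and mad families}, Arch. Math. Logic 37 (1998), 183--197.

\bibitem{BGHR} J.~Brendle, O.~Guzm\'an, M.~Hru\v{s}\'ak and D.~Raghavan, \emph{Combinatorial properties of MAD families}, arXiv:2206.14936.

\bibitem{BY} J.~Brendle and S.~Yatabe, \emph{Forcing indestructibility of MAD families}, Ann. Pure Appl. Logic 132 (2005), 271--312.

\bibitem{Canjar} R.~M.~Canjar, \emph{Mathias forcing which does not add dominating reals}, Proc. Amer. Math. Soc. 104 (1988), 1239--1248.

\bibitem{DT} N.~Dobrinen and S.~Todor\v{c}evi\'c, \emph{A new class of Ramsey-classification theorems and their applications in the Tukey theory of ultrafilters, Part 2}, Trans. Amer. Math. Soc. 367 (2015), 4627--4659.

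\bibitem{FM} V.~Fischer and J.~Millhouse, \emph{Strong projective witnesses}, arXiv:2601.08718.

\bibitem{FS} V.~Fischer and L.~Schembecker, \emph{Universally Sacks-indestructible combinatorial families of reals}, arXiv:2312.10000.

\bibitem{GP} F.~Galvin and K.~Prikry, \emph{Borel sets and Ramsey's theorem}, J. Symbolic Logic 38 (1973), 193--198.

\bibitem{Guzman} O.~Guzm\'an, \emph{P-points, MAD families and cardinal invariants}, PhD thesis, arXiv:1810.09680.

\bibitem{GK} O.~Guzm\'an and D.~Kalajdzievski, \emph{The ultrafilter and almost disjointness numbers}, arXiv:2012.02306.

\bibitem{Hrusak} M.~Hru\v{s}\'ak, \emph{MAD families and the rationals}, Comment. Math. Univ. Carolin. 42 (2001), 345--352.

\bibitem{HG} M.~Hru\v{s}\'ak and S.~Garc\'ia Ferreira, \emph{Ordering MAD families a la Kat\v{e}tov}, J. Symbolic Logic 68 (2003), 1337--1353.

\bibitem{HR} M.~Hru\v{s}\'ak and U.~A.~Ramos-Garc\'ia, \emph{Malykhin's problem}, Adv. Math. 262 (2014), 193--212.

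\bibitem{JS} H.~Judah and S.~Shelah, \emph{The Kunen--Miller chart (Lebesgue measure, the Baire property, Laver reals and preservation theorems for forcing)}, J. Symbolic Logic 55 (1990), 909--927.

\bibitem{Kunen} K.~Kunen, \emph{Set Theory. An Introduction to Independence Proofs}, North-Holland, 1980.

\bibitem{Kurilic} M.~S.~Kurili\'c, \emph{Cohen-stable families of subsets of integers}, J. Symbolic Logic 66 (2001), 257--270.

\bibitem{Laflamme} C.~Laflamme, \emph{Forcing with filters and complete combinatorics}, Ann. Pure Appl. Logic 42 (1989), 125--163.

\bibitem{Mathias} A.~R.~D.~Mathias, \emph{Happy families}, Ann. Math. Logic 12 (1977), 59--111.

\bibitem{MRS} H.~Mildenberger, D.~Raghavan and J.~Stepr\=ans, \emph{Splitting families and complete separability}, Canad. Math. Bull. 57 (2014), 119--124.

\bibitem{NW} C.~St.~J.~A.~Nash-Williams, \emph{On well-quasi-ordering transfinite sequences}, Proc. Cambridge Philos. Soc. 61 (1965), 33--39.

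\bibitem{Pelayo} J.~de~J.~Pelayo G\'omez, \emph{$\fd=\omega_1$ implies $\fa=\omega_1$}, arXiv:2610.00639.

\bibitem{RS} D.~Raghavan and J.~Stepr\=ans, \emph{On weakly tight families}, Canad. J. Math. 64 (2012), 1378--1394.

\bibitem{Shelah} S.~Shelah, \emph{On cardinal invariants of the continuum}, in: Axiomatic Set Theory, Contemp. Math. 31, Amer. Math. Soc., 1984, 183--207.

\end{thebibliography}

\end{document}
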